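\documentclass[12pt]{article}

\usepackage{latexsym,amssymb,amsmath}
\usepackage[T1]{fontenc}
\newcommand{\z}{\mathbb Z}
\newcommand{\q}{\mathbb Q}
\newcommand{\f}{\mathbb F}
\newcommand{\F}{\mathbf F}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\lat}{\mathcal L}
\newtheorem{lem}{Lemma}[section]
\newtheorem{co}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newenvironment{proof}{\textbf{Proof.}}{\hspace*{\fill}$\Box$\medskip}

\begin{document}
\title{Largeness and finite images of deficiency 1 groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a group with a presentation of deficiency 1 is large unless
all of its finite images are metacyclic. Hence a residually finite group of
positive deficiency is large, infinite cyclic or a soluble Baumslag-Solitar
group, and a deficiency 1 group is large exactly when the abelianisation of
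some finite index subgroup needs three generators. This answers two
questions of Button.
\end{abstract}

\section{Introduction}

A group is large when one of its finite index subgroups maps onto the free
group $F_2$. By the theorem of Baumslag and Pride \cite{bp}, this holds for
every group with two more generators than relators. With just one more
generator than relators, that is in deficiency 1, it can fail. The standard
examples are the Baumslag-Solitar groups $BS(m,n)$ with $m,n$ coprime, and
all of their finite images are metacyclic.

Button showed in \cite{b2} Theorem 4.1 that this is the only way in which
largeness can fail for a 2-generator 1-relator group of height 1. He asked
whether every residually finite deficiency 1 group is large or soluble
(Question 18 there), and whether a deficiency 1 group is large if the
abelianisation of a finite index subgroup needs three generators
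(Question 19). He noted that both were unknown even with one relator.

Our main result, Theorem 6.4, is that {\it every group with a presentation
of deficiency 1 is either large or has only metacyclic finite images}. Both
questions therefore have the answer yes (Corollaries 6.5 and 6.6).

Earlier results need special features of the group or of its relators.
Free-by-cyclic groups $F_n\rtimes\z$ with $n\geq 2$ are large by \cite{b1}
if they contain $\z\times\z$, and otherwise by the work of Hagen and Wise
\cite{hw1} and Agol \cite{ag}. The recent preprint \cite{oa} proves that
word hyperbolic 1-relator groups and word hyperbolic ascending HNN extensions
of free groups are virtually special, so the non-elementary ones are large.
A general deficiency 1 group has no such geometry: for instance it may contain
Thompson's group. We shall find the geometry in a quotient instead.

If a deficiency 1 group is not large then, by a theorem of Howie \cite{how},
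the kernel of a map onto $\z$ has no second homology, so its pro-$p$
completions are free. Section 2 is therefore about abstract subgroups of free
pro-$p$ groups. Its first theorem is essentially contained in the recent
solutions \cite{pf1}, \cite{pf2} of the parafree conjecture. We give a proof
because we need to reuse the method for a relative statement, Theorem 2.5.

In Section 3 we show that a subgroup whose translates under an automorphism
keep a non-cyclic intersection gives rise to a periodic element or an
invariant subgroup. In Section 4 we map our group onto HNN extensions of
virtually special hyperbolic groups and control the homology of their finite
covers. Section 5 shows that finite images of an invariant mapping torus
extend to the whole group. This combines the degree argument of Gerstenhaber
and Rothaus \cite{gr} with Hrushovski's theorem on the Frobenius map, which
Borisov and Sapir \cite{bs} first connected with mapping tori. The main theorem
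is proved in Section 6, and Section 7 lists some remaining questions.

\section{Subgroups of free pro-$p$ groups}

Throughout this section $\F$ is a finitely generated free pro-$p$ group and
$\Pi$ is a countable subgroup of $\F$ which does not contain $\z\times\z$.
It is residually torsion free nilpotent, so roots are unique, and the
Frattini series of $\F$ shows that it is RFRS (residually finite rationally
soluble). A finitely generated closed subgroup of $\F$ is a free factor of an
open subgroup \cite{lu}.

The rational group algebra of a locally indicable group, such as $\Pi$, lies
in Linnell's division ring $D=D_\Pi$, and rank over $D$ is von Neumann rank
\cite{jl}. We use the following standard facts.\\
(1) For $\Gamma\leq\Pi$ the map $D_\Gamma\otimes_{\q\Gamma}\q\Pi\to D$ is
injective, and it is bijective if the index is finite.\\
(2) If $\Gamma/N\cong\z$ then $D_N\otimes_{\q N}\q\Gamma$ is a skew Laurent
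polynomial ring $D_N[s^{\pm1}]$ with field of fractions $D_\Gamma$. A finitely
generated module over it is torsion exactly when it has finite dimension
over $D_N$.\\
(3) (Approximation, \cite{j1}.) Along a sequence of amenable quotients
converging to $\Pi$, the normalised ranks of a matrix over $\q\Pi$ converge to
its rank over $D$.\\
(4) Over the group algebra of a free group, submodules of free modules are
free \cite{cohn}. Over a subring of a division ring, finitely generated flat
modules are projective \cite{jon}.

We write $b(\Gamma)=\dim H_1(\Gamma;D)$ for the first $L^2$-Betti number,
$\beta_1$ for the ordinary one, and $I_\Gamma$ for the augmentation ideal.

\begin{lem}
Let $E\leq\Pi$ be finitely generated, with closure of rank $r$. If $r\geq2$
then $H_1(E;D)\to H_1(\Pi;D)$ is non-zero. If $E$ is dense then this map has
rank at least $r-1$.
\end{lem}
\begin{proof}
Using (1), replace $\F$ by an open subgroup having the closure of $E$ as a
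free factor. Let $V$ be the regular $\q_p$-representation of a finite quotient
of $\F$. The map from $H_1(E;V)$ to the continuous homology $H_1(\F;V)$ has
rank at least $(r-1)\dim V$, and it factors through $H_1(\Pi;V)$. The rank
over $D$ is computed from finitely many generators and relations of $\Pi$, and
the same matrices bound the rank over $V$ from above. Now apply (3).
\end{proof}

Thus non-cyclic finitely generated subgroups have $b\geq1$. The next lemma
rests on Kielak's Theorem 5.2 in \cite{ki}: if $\Gamma$ is finitely generated
and RFRS, then a matrix over $\q\Gamma$ which is invertible over $D$ is
invertible over the Novikov rings of both $\psi$ and $-\psi$, for all $\psi$
in a non-empty open set of characters of some finite index subgroup. The idea
of deducing projectivity over the kernel is Fisher's \cite{fi}.

\begin{lem}
Let $1\neq\Gamma\leq\Pi$ be finitely generated and let $\Delta$ be a finitely
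generated $\q\Gamma$-module. There are a finite index subgroup $\Gamma_1$ and
a surjection $\psi:\Gamma_1\to\z$, with kernel $N$, such that over $R=\q N$ we
have $\Delta=M/T$, where $M$ is projective and $T$ spans a finite dimensional
subspace of $D_N\otimes_RM$. We can treat finitely many modules at once, and can
ask that $N$ meet all conjugates of finitely many given cyclic subgroups
trivially.
\end{lem}
\begin{proof}
Choose generators of $\Delta$, and relations forming a $D$-basis for the span
of all relations. Let these be the rows of a matrix $X$ with cokernel $M$, and
let $T$ be the kernel of $M\to\Delta$. Complete $X$ to a matrix invertible
over $D$ and apply Kielak's theorem. As $T$ dies in $D\otimes M$, its span is
finite dimensional by (2).

Now $X$ has right inverses $Y_+$ and $Y_-$ whose $\psi$-degrees are bounded
below and above respectively. Let $\pi_+$ and $\pi_-$ be the projections to
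degrees $\geq0$ and $<0$. Then $y\mapsto\pi_-(yY_+)+\pi_+(yY_-)$ is an
$R$-linear left inverse of $x\mapsto xX$, so $M$ is projective over $R$.

For several modules use a block sum. For the last condition, first pass to a
normal finite index subgroup in whose rational homology the cyclic subgroups
survive, and choose $\psi$ generically in its open set.
\end{proof}

\begin{thm}
Let $1\neq\Gamma\leq\Pi$ be finitely generated.\\
(i) If $N$ is given by Lemma 2.2 for $I_\Gamma$ then $N$ is free, and no
element of $\Gamma_1\setminus N$ normalises a non-trivial finitely generated
subgroup of $N$.\\
(ii) $\Gamma$ is word hyperbolic, locally quasiconvex and virtually compact
special. It has cohomological dimension at most 2 and $H_2(\Gamma;D)=0$.\\
(iii) $\Gamma$ has only finitely many conjugacy classes of finitely generated
one ended subgroups with a given value of $b$.
\end{thm}
\begin{proof}
Make $M$ a summand of a free $R$-module. Then $T$ lies in finitely many
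coordinates $R^n$, and the other coordinates define $R$-linear maps
$I_\Gamma\to R$. So the subspace of $D_N\otimes_RI_\Gamma$ killed by all
$R$-linear maps $I_\Gamma\to R$ is finite dimensional. It is also invariant
under $s$, so it dies in $D\otimes I_\Gamma$.

Suppose $E\leq N$ is finitely generated and one ended. Then $H^1(E;R)=0$, so
all of these maps vanish on $H_1(E;D_N)$. Hence $H_1(E;D)\to H_1(\Gamma;D)$ is
zero, contrary to Lemma 2.1. By the theorems of Stallings and Grushko, $N$ is
locally free. So $I_\Gamma$ is flat over $R$ and $T$ is pure in $M$. Then
$R^n/T$ is flat, hence projective, and $T$ is a summand of $M$. Thus $I_\Gamma$
is projective over $R$, and $N$ is free by \cite{dun}.

The mapping torus of an injective endomorphism of a non-trivial finitely
generated free group is non-cyclic and has $b=0$. So $\Gamma$ contains none,
which finishes (i). A finitely generated free-by-cyclic group containing no
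such mapping torus is hyperbolic and locally quasiconvex by Linton \cite{li}.
By \cite{fh}, $\Gamma_1$ is cyclic or an HNN extension of a finitely generated
free group over a proper free factor, so it is virtually compact special by
Wise's hierarchy theorem \cite{wise}. The rest of (ii) holds for any torsion
free virtually free-by-cyclic group.

The free factor is quasiconvex, so has finite height \cite{gmrs}. Abdenbi and
Wise \cite{aw} prove that the 2-complex of the HNN extension then has negative
immersions. That is, for compact connected immersed complexes $Y$ with
$\pi_1Y\neq1$ and without free faces or isolated edges, the number of 2-cells
is at most a constant times $-\chi(Y)$. Folding a presentation shows that each
finitely generated one ended $E\leq\Gamma_1$ is the fundamental group of such a
$Y$, and $-\chi(Y)\leq b(E)$. This gives (iii) for $\Gamma_1$. It follows for
$\Gamma$ because infinite quasiconvex subgroups have finite index in their
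commensurators.
\end{proof}

Given a set $\Omega$ with a group action and a field $k$, let
$\Delta_k(\Omega)$ be the kernel of the augmentation $k\Omega\to k$. We omit
$k$ when it is $\q$. A free splitting of a group $N$ is an action on a tree
with trivial edge stabilisers. We call it {\bf thin} for the $N$-set $\Omega$
if no edge lies on both an axis of an element of $N_x$ and an axis of an
element of $N_y$, for distinct $x,y\in\Omega$. This property passes to
subgroups of $N$.

\begin{lem}
Let the free group $N$ act on $\Omega$. Suppose there are finitely many thin
splittings such that no non-trivial element of a point stabiliser is elliptic
in all of them. Then $\Delta(\Omega)$ is flat over $\q N$.
\end{lem}
\begin{proof}
For any module $V$, the group $\Tor_1(V,\Delta(\Omega))$ is the kernel of
\[\bigoplus_{x\in N\backslash\Omega}H_1(N_x;V)\to H_1(N;V).\]
Compare the Mayer-Vietoris sequence of $N$ on the first tree with those of the
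$N_x$ on their minimal subtrees. Thinness says that the map on the edge terms
is injective. Also the homology of the vertex groups injects into $H_1(N;V)$.
So our kernel comes from the corresponding kernels for the vertex groups.
Repeating with the other trees, we reach subgroups which act freely on
$\Omega$, and for these the kernel is zero.
\end{proof}

A finite family $\{B_i\}$ of non-trivial finitely generated subgroups of
$\Gamma\leq\Pi$ is {\bf independent} if $\bigoplus H_1(B_i;D)\to H_1(\Gamma;D)$
is injective. With $\Omega=\bigsqcup\Gamma/B_i$ this says that
$\Tor_1(D,\Delta(\Omega))=0$, so by (1) it is inherited on intersecting with a
finite index subgroup. Part (i) below is the $L^2$-subgroup rigidity proved for
free groups in \cite{j3}, and known also for virtually free-by-cyclic groups
(see \cite{cg}). Part (ii) is what we mainly need.

\begin{thm}
Let $\Gamma\leq\Pi$ be finitely generated.\\
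(i) Each non-trivial finitely generated $B\leq\Gamma$ lies in an independent
subgroup $P$ of $\Gamma$ for which $H_1(B;D)\to H_1(P;D)$ is onto.\\
(ii) If $\{B_i\}$ is independent in $\Gamma$ and $\Omega=\bigsqcup\Gamma/B_i$
then $\Delta_k(\Omega)$ has flat dimension at most 1 over $k\Gamma$, for every
field $k$.
\end{thm}
\begin{proof}
In (i) put $\Omega=\Gamma/B$. Apply Lemma 2.2 to $I_\Gamma$ and
$\Delta=\Delta(\Omega)$. As $N$ is free so is $M$, and therefore $\Delta$ is
the sum of a finitely generated $R$-module and a free one.

The $R$-linear maps $\Delta\to R$ are those of the form
\[x-y\mapsto\sum_{g\in N}\big(\phi(g^{-1}x)-\phi(g^{-1}y)\big)g,\]
where $\phi:\Omega\to\q$ is any function making all these sums finite. Such
functions form an algebra. Write $x\sim y$ if none of them separates $x$ from
$y$; this relation is $\Gamma_1$-invariant. The algebra takes arbitrary values
on finitely many classes, so the common kernel of all $R$-linear maps
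$\Delta\to R$ is the span $\Delta_0$ of the $x-y$ with $x\sim y$. A finitely
generated module whose elements are separated by maps to $R$ embeds in some
$R^n$, so is free. It follows that $\Delta/\Delta_0$ is free and that
$\Delta_0$ is a finitely generated summand of $\Delta$ over $R$.

(i) Let the elements $g_iB-g_i'B$ generate $\Delta_0$ over $R$ and put
$P=\langle B,g_i^{-1}g_i'\rangle$. The kernel $\Delta_P$ of
$\Delta\to\Delta(\Gamma/P)$ is generated over $\q\Gamma$ by $\Delta_0$. So
$D\otimes\Delta_P=0$ by (2), which is the surjectivity. As $\Delta/\Delta_0$ is
free over $R$, the group $\Tor_1(D,\Delta)$, computed over $\Gamma_1$, comes
from $\Delta_0$ and hence from $\Delta_P$. The long exact sequence now gives
$\Tor_1(D,\Delta(\Gamma/P))=0$.

(ii) We claim that $\Delta_0=0$. Suppose that $C$ is a class with more than
one point, with stabiliser $N_C$ in $N$. There are finitely many $N$-orbits of
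such classes, and $\Delta(C)$ is finitely generated over $\q N_C$. So $N_C$ has
finitely many orbits on $C$, with stabilisers $N_1,\ldots,N_n$ say, and there
is a surjection $F*N_1*\cdots*N_n\to N_C$ with $F$ free of finite rank.

Now $\Tor_1^R(D_N,\Delta)$ is finitely generated over $D_N[s^{\pm1}]$, and it
is torsion by independence. So $\bigoplus H_1(N_i;D_N)\to H_1(N_C;D_N)$ has
finite dimensional kernel. The rational relation module of our surjection is
free, and we conclude that it has finite rank. Choose $N_i=S_i*C_i$, with $S_i$
finitely generated, so that generators of this module are represented in
$F*S_1*\cdots*S_n$, and let $P$ be the image of this subgroup. The kernel of
$P*C_1*\cdots*C_n\to N_C$ is free with no rational first homology, so it is
trivial. Thus $N_C$ has a splitting with one vertex group $P$ and a loop for
each basis element of each $C_i$. It is thin for $C$, and the elliptic
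subgroups of $N_i$ are conjugate into $S_i$.

Consider the non-trivial subgroups of point stabilisers which are maximal
among those elliptic in every thin splitting of $N_C$. Chains of free factor
systems in $S_i$ are finite. Hence these subgroups are determined by finitely
many splittings, are finitely generated, and form finitely many conjugacy
classes. Some element of $\Gamma_1\setminus N$ preserves $C$ and so permutes
these classes. By Theorem 2.3 (i) there are none. Lemma 2.4 now shows that
$\Delta(C)$ is flat, hence projective. But $\Delta_0$ has no non-zero map to
$R$, and the claim follows.

So the functions $\phi$ separate points, and so do the indicator functions of
their level sets, which make sense over any field $k$. As above, finitely
generated $kN$-submodules of $\Delta_k(\Omega)$ are then free. Thus
$\Delta_k(\Omega)$ is flat over $kN$ and has flat dimension at most 1 over
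$k\Gamma_1$. Its flat dimension over $k\Gamma$ is finite, so is unchanged by
passing to a finite index subgroup.
\end{proof}

The argument for (ii) in the following corollary is that of Antol\'{\i}n and
Jaikin-Zapirain \cite{aj}.

\begin{co}
Let $\{B_i\}$ be independent in the finitely generated group $\Gamma$.\\
(i) $H_2(B_i;k)\to H_2(\Gamma;k)$ is injective for every field $k$. If
$H_2(\Gamma;\q)=0$ then the torsion subgroup of $H_1(B_i;\z)$ injects into
$H_1(\Gamma;\z)$.\\
(ii) For finitely generated $C\leq\Gamma$ the map
$\bigoplus_{x\in C\backslash\Omega}H_1(C_x;D)\to H_1(C;D)$ is injective. In
particular a non-cyclic $C$ fixes at most one point of $\Omega$.
\end{co}
\begin{proof}
The first statement holds because $\Tor_2(k,\Delta_k(\Omega))=0$. If
$H_2(\Gamma;\q)=0$ then both groups have $H_2(\,\cdot\,;\z)=0$, so
$H_2(\,\cdot\,;\f_\ell)$ is the $\ell$-torsion of $H_1$. For (ii), flat
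dimension 1 and fact (1) show that $\Tor_1^{\q C}(D_C,\Delta(\Omega))$ embeds
in $\Tor_1^{\q\Gamma}(D,\Delta(\Omega))=0$.
\end{proof}

Finally we need to know that roots are adjoined freely. A closely related
result is proved in \cite{j2}.

\begin{lem}
Let $a_1,\ldots,a_n$ generate pairwise non-conjugate maximal cyclic subgroups
of $B$, let $h_i\in\Pi$ be a root of $a_i$, and suppose that $B$ is independent
in $\Gamma=\langle B,h_1,\ldots,h_n\rangle$. Then $\Gamma$ is the amalgam of
$B$ and the $\langle h_i\rangle$ over the $\langle a_i\rangle$.
\end{lem}
\begin{proof}
The kernel $Z$ of the map from the amalgam to $\Gamma$ acts freely on the
Bass-Serre tree. The quotient is a graph $Y$ with edge set
$\bigsqcup\Gamma/\langle a_i\rangle$, and we must show it has no circuit. The
$\q\Gamma$-module $H_1(Y;\q)=H_1(Z;\q)$ is finitely generated, and
$D\otimes H_1(Y;\q)=0$ by independence and the five term exact sequence.
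Choose $N$ as in Theorem 2.3, acting freely on the edges. Then $H_1(Y;\q)$ is
free over $R$, of finite rank by (2). So it is spanned by the $N$-translates of
finitely many circuits.

Consider the blocks (2-connected components) of $Y$ that contain circuits.
They form finitely many $N$-orbits. The spanning circuits inside one block are
connected to each other through shared edges, and each edge lies on finitely
many of them. So the stabiliser in $N$ of a block acts properly and
cocompactly on a connected graph, and is finitely generated. It is normalised
by an element of $\Gamma_1\setminus N$ which preserves the block, so it is
trivial and the block is finite. A power of this element now fixes two edges at
a vertex in $\Gamma/B$. This is impossible because the $\langle a_i\rangle$
form a malnormal family in $B$.
\end{proof}

\section{Subgroups that persist under an automorphism}

Now let $t$ act on $\Pi$ by an automorphism. An element $u\neq1$ of $\Pi$ is
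{\bf periodic} if, for some $i\neq0$, non-trivial powers of $u$ and
$t^iut^{-i}$ are conjugate in $\Pi$. An independent family $\mathcal B$ of
non-cyclic subgroups is {\bf persistent} if there is $k\geq1$ such that, for
every $n$, some non-cyclic finitely generated subgroup is conjugate into a
member of each of
$\mathcal B,\,t^k\mathcal Bt^{-k},\ldots,t^{kn}\mathcal Bt^{-kn}$. Families of
this kind obstruct acylindricity in HNN extensions; compare \cite{km} Section 5
and \cite{oa} for 1-relator groups.

We start with a lemma on free groups. A core graph is a finite connected graph
without vertices of valence 1, immersed in a fixed rose. In rank $r\geq2$ it has
at most $2r$ branch vertices, which cut it into at most $3r$ arcs.

\begin{lem}
Let $Y_1,Y_2,Y$ be core graphs of rank $r\geq2$, where $Y$ is the core of a
component of the fibre product of $Y_1$ and $Y_2$. Suppose every edge of $Y_1$
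and $Y_2$ has at least $m$ preimages in $Y$. If $m$ is large in terms of $r$
then some loop in $Y_1$ or $Y_2$ has a closed elevation to $Y$ of degree at
least $m/c$, where $c$ depends only on $r$.
\end{lem}
\begin{proof}
We write $c$ for various constants depending on $r$. Let $e$ be a longest arc of
$Y_1$ or $Y_2$, say of $Y_1$, with length $\ell$ and with label of least period
$\pi$. It has at least $m$ lifts to $Y$, so its label can be read along $m$
different paths in $Y_2$.

By the critical factorisation theorem (\cite{lo} Chapter 8) there is a position
in the label at which every local repetition has length at least $\pi$. At this
position the $m$ paths are at distinct vertices. If two of them are inside the
same arc and have the same direction then the word between them is a local
repetition, so they are at least $\pi$ apart. Hence $m\leq2r+6r(\ell/\pi+1)$,
and $\ell/\pi$ is large.

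Let $u$ be a cyclic conjugate of the period in which no proper prefix is a
suffix. In each graph call a vertex a station if $u$ can be read both into it
and out of it. As before, stations in the same directed arc are at least $\pi$
apart, so $Y_2$ has at most $c\ell/\pi$ of them. Reading $u$ organises the
stations into cycles and maximal finite runs. Mark a station if a path reading
$u$ or $u^2$ into it meets a branch vertex. Each graph has at most $c$ marked
stations, and every cycle contains one.

Fix a station $x$ in the middle of $e$, and consider the finite runs of $Y$
which contain a preimage of $x$. The first station of such a run is reached in
$Y$ by a path of length $2\pi$ whose label ends in $u$ but is not $u^2$. So its
image in each $Y_i$ is either marked or the first station of a finite run. In
the second case that run is the one through $x$, or else it is a run of $Y_2$
with at least $\ell/\pi-4$ stations, and there are at most $c$ of those. Thus
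we are considering at most $c$ runs of $Y$.

If $x$ lies on a finite run then each of them contains one preimage of $x$.
Otherwise $x$ lies on a cycle with at least $\ell/\pi-4$ stations. Then our
runs project to finite runs in $Y_2$, because two cycles would give a cycle in
$Y$. So they have at most $c\ell/\pi$ stations, and at most $c$ of these lie
over $x$. In both cases all but $c$ preimages of $x$ lie on cycles of $Y$, and
there are at most $c$ cycles.
\end{proof}

\begin{thm}
Suppose that $\Pi$ has a persistent family but no periodic element. Then there
are an independent subgroup $U$ and $w\in(\Pi\rtimes\langle t\rangle)\setminus\Pi$
such that either $U$ is a closed surface group normalised by $w$, or $U$ is
free and non-abelian and conjugation by $w$ is an irreducible endomorphism
of $U$.
\end{thm}
\begin{proof}
Choose a persistent $\mathcal B$ for which $b(\mathcal B)=\sum b(B)$ is least,
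and replace $t$ by $t^k$. Let $\mathcal B_n$ be the family, up to conjugacy, of
non-cyclic intersections $B_0\cap\cdots\cap B_n$ with $B_i$ conjugate to a
member of $t^i\mathcal Bt^{-i}$. By Corollary 2.6 (ii) it is independent, with
$b(\mathcal B_{n+1})\leq b(\mathcal B_n)$. It is also persistent, so equality
holds. Therefore the two maps $\mathcal B_{n+1}\to\mathcal B_n$, which forget
the last term, or forget the first and translate, are onto. For large $n$ they
are bijections, and they differ by a permutation of finite order. So a single
member $C$ of $\mathcal B_n$ is persistent, and by minimality it is the only
member.

We may thus start again with $\mathcal B=\{C\}$, and each $\mathcal B_n$ has
one member. Choose conjugates $C_i$ of $t^iCt^{-i}$, for $i\in\z$, so that
every $C_{[i,j]}=C_i\cap\cdots\cap C_j$ is non-cyclic. These groups are
independent and have the same value of $b$. By uniqueness, $t$ followed by an
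inner automorphism takes $(C_i,\ldots,C_j)$ to $(C_{i+1},\ldots,C_{j+1})$.

Suppose that no $C_{[0,n]}$ is free. Take $n$ large and a one ended free factor
$U$ of $C_{[0,n]}$. The groups $t^{-i}Ut^i$ for $0\leq i\leq n$ are conjugate
into $C$, so two are conjugate by Theorem 2.3 (iii), and some $w$ normalises
$U$. A one ended torsion free hyperbolic group which is not a closed surface
group has finite outer automorphism group or a canonical splitting over cyclic
subgroups \cite{bf}, \cite{bow}. Either would give a periodic element, so $U$ is
a closed surface group.

Otherwise we replace $C$ by a free $C_{[0,n]}$. Now all $C_{[i,j]}$ are free of
the same rank $r\geq2$, and by independence none lies in a proper free factor of
another. Let $\Theta^k(n)$ be the free factor system of $C_{[0,n]}$ consisting
of the maximal non-trivial subgroups which are elliptic in every splitting that
is thin for $C_{[0,n]}/C_{[-k,n]}$. Write $\Theta\leq\Theta'$ if each member of
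$\Theta$ is conjugate into a member of $\Theta'$. Restricting splittings gives
the first two of the relations
\begin{equation}
\Theta^k(n+1)\leq\Theta^k(n),\quad t^{-1}\Theta^k(n+1)t\leq\Theta^{k+1}(n),
\quad\Theta^k(n)\leq\Theta^{k+1}(n).\tag{3.1}
\end{equation}
For the third, $C_{[-k-1,n]}$ lies in no proper free factor of $C_{[-k,n]}$. So
in any free splitting the translates of its minimal subtree cover that of
$C_{[-k,n]}$, and thinness for $k+1$ implies thinness for $k$.

We claim that, after replacing $t$ by $t^{-1}$ if necessary, for every $k$ the
system $\Theta^k(n)$ is proper for all large $n$. If not then there is $k$ such
that no $C_{[i,j]}$ has a non-trivial splitting which is thin for the cosets of
$C_{[i-k,j]}$, or for those of $C_{[i,j+k]}$. Then each edge in the core graph
of $C_{[i,j]}$ has at least two preimages in the core graphs of both subgroups.
Apply Lemma 3.1 inside $C_0$ to $C_{[0,n]}$, $C_{[-n,0]}$ and $C_{[-n,n]}$,
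with $m=2^{\lfloor n/k\rfloor}$. We obtain an element $v$, say of $C_{[0,n]}$,
such that $\langle v\rangle\cap C_{[-n,n]}$ has finite index at least $m/c$ in
$\langle v\rangle$.

Each step in the chain $\langle v\rangle\cap C_{[-i,n]}$, $0\leq i\leq n$, has
index bounded by the size of the core graph of $C_{[-1,0]}$ in $C_0$. If the
step from $i$ to $i+1$ is proper then a power of $t^ivt^{-i}$ is conjugate into
$C_{[-1,0]}\cap gC_{[-1,0]}g^{-1}$ for some $g\in C_0\setminus C_{[-1,0]}$.
These intersections are cyclic and form finitely many conjugacy classes. For
large $n$ the same class occurs twice, so $v$ is periodic. This proves the
claim.

Let $\theta^k$ be the eventual value of $b(\Theta^k(n))$ as $n$ increases. It
is non-decreasing in $k$ and less than $b(C)$. Take $k$ where it is greatest.
For large $n$ the systems $\Theta^k(n)$ and $\Theta^{k+1}(n)$ then have the
same non-cyclic members. If there are any then (3.1) shows that they form a
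persistent family, contrary to minimality.

So for large $n$ the system $\Theta^{r+1}(n)$ consists of at most $r$ cyclic
groups. If $u\neq1$ lay in a member of $\Theta^1(n+r)$ then by (3.1) each of
$u,t^{-1}ut,\ldots,t^{-r}ut^r$ would be conjugate into one of them, making $u$
periodic. Thus $\Theta^1(n')$ is empty for $n'=n+r$. By Lemma 2.4 the module
$\Delta(C_{[0,n']}/C_{[-1,n']})$ is flat, hence projective. It dies over $D$,
so it is zero. Therefore $U=C_{[0,n']}$ lies in $C_{[-1,n'-1]}$, which gives
$w$ with $wUw^{-1}\leq U$. A proper free factor of $U$ that is mapped into a
conjugate of itself by a power of $w$ would contain a periodic element if
cyclic, and would contradict minimality otherwise. So the endomorphism is
irreducible.
\end{proof}

\section{Quotients that are HNN extensions}

Let $G$ be finitely presented and not large, let $\chi:G\to\z$ be onto with
kernel $K$, and let $\chi(t)=1$. Write $\lat$ for the set of finite index
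subgroups of $K$ that are normal in $G$. For $J\in\lat$ the
$\z[t^{\pm1}]$-modules $H_1(J;\z)$ and $H_2(J;\z)$ are finitely generated.
Howie's Theorem A in \cite{how} says that, in a finitely presented group which is
not large, the kernel of a map onto $\z$ has finite dimensional first homology
over $\q$ and over every $\f_q$.

Let $J^\omega$ be the intersection of the kernels of all maps from $J$ to
torsion free nilpotent groups, and suppose that $H_2(J;\q)=0$. Then
$J/J^\omega$ embeds in the rational Malcev completion of a free group
\cite{st}, where commuting elements have proportional logarithms. So
centralisers of its non-trivial elements embed in $\q$. For almost all primes
$q$ we have $H_2(J;\f_q)=0$, and the pro-$q$ completion of $J$ is free of rank
$\beta_1(J)$. Comparing the ranks of nilpotent quotients shows that the image of
$J$ in it is $J/J^\omega$. Thus Sections 2 and 3 apply to $J/J^\omega$.

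Say that $J$ is {\bf below} $J_0$ if there is a chain $J_0\geq J_1\geq\cdots\geq J_n=J$
in $\lat$ where each $J_{i+1}$ contains the kernel of $J_i\to H_1(J_i;\q)$. We
call $(G,\chi)$ {\bf admissible} if there are $L_0\in\lat$ of odd index in $K$
with $\beta_1(L_0)\geq2$, and a finite set $\Sigma$ contained in every subgroup
below $L_0$, such that $H_2(J;\q)=0$ whenever $\Sigma\subseteq J\in\lat$. Our
aim is to show that there are no admissible pairs. The set $\Sigma$ and the odd
index are needed only for an induction in Section 6. Until then we assume that
$(G,\chi)$ is admissible.

\begin{lem}
There is $L$ of odd index below $L_0$ such that, for $\Pi=L/L^\omega$, the map
$H_1(L;D_\Pi)\to H_1(\Pi;D_\Pi)$ is an isomorphism of finite dimensional spaces.
\end{lem}
\begin{proof}
We begin with a remark about any $J\in\lat$. Present $J\langle t\rangle$ with
generators $t$ and a finite set $S\subseteq J$, and with relators which are
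words in $S$ and $tSt^{-1}$. Let $J$ map to the units of a division ring $E$
which has an automorphism compatible with $t$. A derivation $J\to E$ is a
sequence $(v_i)_{i\in\z}$ in $E^S$ subject to linear conditions on consecutive
terms. The spaces of those $v_0$ that extend $n$ steps in a given direction
decrease with $n$, and are constant once they repeat, hence for $n\geq|S|$. So
the dimension $r(E)$ of the space of $v_0$ that extend to derivations is
determined by the ranks over $E$ of finitely many fixed matrices over $\z J$.

We have $\dim H_1(J;E)\geq r(E)-1$. Equality holds if $E$ is the Linnell ring
of a non-trivial residually torsion free nilpotent quotient. Indeed a non-zero
derivation with $v_0=0$ gives infinitely many independent ones by truncating and
translating. Then $H_1(J;E)$ has a free summand over $E[t^{\pm1}]$, so there is a
finitely supported derivation. Ranks do not increase under the augmentation, so
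there is also one over $\q$, contrary to $\beta_1(J)<\infty$.

For $L$ below $L_0$ the group $L_0/L^\omega$ is RFRS, so has a Linnell
division ring. Hence
\[a(L)=\frac{\dim H_1(\Pi;D_\Pi)}{[L_0:L]}\quad\text{and}\quad
d(L)=\frac{\dim H_1(L;D_\Pi)}{[L_0:L]}\]
are integers with $a(L)\leq d(L)$, and they are bounded by the size of $S$ for
$L_0$. Choose $L$ of odd index with $a(L)$ greatest. By Lemma 2.1 we have
$a(L')\geq(\beta_1(L')-1)/[L_0:L']$. So to prove $a(L)=d(L)$ it is enough to find
$L'$ below $L$, of large odd index, with $\beta_1(L')/[L_0:L']>d(L)-\frac12$.

Let $L_1$ be the preimage of a deep term in the Frattini series of a free
pro-$q$ completion of $L$, with $q$ odd. Let $W$ be $H_1(L_1/L^\omega;\z)$ modulo
torsion. The corresponding extensions of $W$ by $L/L_1$ are torsion free and
converge to $\Pi$. Approximation and the remark show that, for $L_1$ deep enough,
$\dim H_1(L_1;\q(W))\geq d(L)[L_0:L_1]$.

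Let $\tau$ be a power of $t$ acting trivially on $K/L_1$, and for an integer $m$
let $W_m$ be the odd part of $W/(\tau-m)W$. Identify $W$ with a group between
$\z^l$ and $\z[1/n]^l$, with $n$ even. Let $m\to\infty$ along an arithmetic
progression on which $(\tau-m)^{-1}$ is bounded at each prime dividing $n$. If
$x\in W$ dies in $W_m$ then $(\tau-m)^{-1}x$ has bounded denominators, yet it
tends to zero in $\mathbb R^l$. So each $x\neq0$ survives in the finite group
$W_m$ for large $m$. Consequently the proportion of characters $\lambda$ of $W_m$
which kill a given non-zero element of $\z W$ tends to zero.

On the field $\q(\lambda)$ the Galois automorphism $\zeta\mapsto\zeta^m$ is
compatible with $\tau$, so the remark applies to it. It follows that
$\dim H_1(L_1;\lambda)\geq d(L)[L_0:L_1]$ for a proportion of the $\lambda$
tending to 1. We take $L'$ to be the kernel of $L_1\to W_m$.
\end{proof}

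Fix this $L$ and $\Pi$, and put $\overline G=G/L^\omega$ and
$\overline K=K/L^\omega$. Note that $\Sigma\subseteq L^\omega$ and
$b(\Pi)\geq1$. From now on we may replace $t$ by any $w\notin K$ and $G$ by
$K\langle w\rangle$. This does not affect Lemma 4.1, nor the condition on $H_2$
once finitely many conjugates have been added to $\Sigma$.

Call a finitely generated $B\leq\Pi$ spanning if $H_1(B;D)\to H_1(\Pi;D)$ is
onto, and {\bf basic} if it is an isomorphism. Every spanning subgroup lies in a
basic one: apply Theorem 2.5 (i) in a subgroup where the kernel of this map has
already died. Two basic subgroups with a common spanning subgroup generate a
basic subgroup $B$, because $D\otimes I_B$ is then spanned by either of them.

Take a finitely generated $A_0\leq\overline K$ which maps onto $K/L$ and has
$A_0\cap\Pi$ spanning. Put $A_1=\langle A_0,tA_0t^{-1}\rangle$, and let $A_2$ be
generated by $A_1$ and a basic subgroup containing $A_1\cap\Pi$. Set
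\[A=\langle t^iA_2t^{-i}:|i|\leq n\rangle,\qquad H=\langle A,tAt^{-1}\rangle.\]
Repeated use of the previous observation shows that $A\cap\Pi$ and $H\cap\Pi$ are
basic. Let $G_A$ be the HNN extension of $H$ in which $t$ conjugates $A$ to
$tAt^{-1}$. If $A_0$ is large then the relators of $G$ hold in $G_A$. If $n$ is
then large, $A_2$ is generated by conjugates of generators of $G$ that lie in
$A$, or is contained in a subgroup so generated, and we obtain surjections
$G\to G_A\to\overline G$. We call such an $A$ a {\bf window}. Windows can be
chosen so that any given finite subset of $L^\omega$ dies in $G_A$.

Suppose that $J\in\lat$ contains the kernel of $G\to G_A$. We write $J_A$ for its
image, and $A\cap J$ for $A\cap J_A$. Then
\begin{equation}
A\text{ maps onto }K/J.\tag{4.1}
\end{equation}
For otherwise $A$ and $tAt^{-1}$ have proper images in the image of $H$, so $G$
maps onto an HNN extension of a finite group over proper subgroups, which is
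large. Hence $J_A$ is an amalgam of copies of $H\cap J$ along a line, and over any
field there is an exact sequence
\begin{equation}
\cdots\to H_i(A\cap J)[t^{\pm1}]\to H_i(H\cap J)[t^{\pm1}]\to H_i(J_A)\to\cdots
\tag{4.2}
\end{equation}
whose first map has degree 1 in $t$. Looking at minors, we see that if $H_i(J_A)$
has finite dimension then this is at most $\dim H_i(H\cap J)$. The same holds
for pairs. If $J\leq L$ then $J_A\langle t\rangle$ has a finite classifying
space and Euler characteristic zero. Moreover Corollary 2.6 (i) shows that
$H_3(J_A)=0$ and that $H_2(H\cap J)$ embeds in $H_2(J_A)$. By Howie's theorem and
the Euler characteristic, $H_2(J_A)$ is then finite dimensional.

We shall count homology modulo $q$ in covers of $q$-power degree.

\begin{lem}
Let $X$ be a matrix over $\z\Gamma$, where $\Gamma\leq\Pi$. The following holds
for almost all primes $q$. If $\Gamma_j$ is normal of $q$-power index in $\Gamma$
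and lies in the $j$th Frattini subgroup of the pro-$q$ completion $\F$ of $L$, then
the normalised rank of $X$ over $\f_q[\Gamma/\Gamma_j]$ tends to its rank $r$
over $D$.
\end{lem}
\begin{proof}
The upper bound follows from approximation in characteristic zero. The rank $r$
is attained in a torsion free nilpotent quotient of $\Pi$. There some product
$PXQ$ of integral matrices is diagonal of size $r$ with non-zero entries, and
these stay non-zero modulo almost all $q$. The completed $\f_q$-algebra of
$\F/\gamma_c\F$ is a Noetherian domain, so by Harris's theorem (see \cite{blls})
the normalised ranks of these entries in its finite quotients tend to 1. Finally
normalised ranks modulo $q$ do not decrease in further normal covers of $q$-power
degree.
\end{proof}

\begin{thm}
Each window $A$ lies in a window $A^*$ with the following property. If $J\in\lat$
lies in $L$ and contains the kernel of $G\to G_{A^*}$ then
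\[H_2(J_A;\q)=0,\qquad H_2(H\cap J;\q)=0,\qquad H_1(J;\q)\cong H_1(J_A;\q).\]
\end{thm}
\begin{proof}
The kernel $Z$ of $G\to G_A$ is normally generated by finitely many
$g\in L^\omega$. By Lemma 4.1 the Fox vector of each $g$ is a $D$-linear
combination of the Fox vectors of finitely many relators of $L$. Choose $A^*$ so
that $\Sigma$ dies in $G_{A^*}$ and all group elements occurring in these vectors
map into $A^*$.

Given $J$, take a large prime $q$, and let $J^j$ be the intersection of $J$ with
the preimage of the $j$th Frattini subgroup of $\F$. With coefficients in $\f_q$
we have $H_2(J)=0$, hence $H_2(J^j)=0$. So there is an exact sequence
\[0\to H_2(J^j_A)\to Z/[Z,J^j]Z^q\to H_1(J^j)\to H_1(J^j_A)\to0.\]
Let $e_j$ be the dimension of the term containing $Z$. Both $1-\dim H_1(J^j)$
and the Euler characteristic of $J^j_A$ are multiplicative in these covers,
because the regular module of a $q$-group has trivial composition factors.
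Therefore $e_j=[J:J^j]\,e_0$.

On the other hand $\dim H_2(J_A^j)\leq\dim H_2(H\cap J^j)=o([J:J^j])$ by (4.2) and
Lemma 4.2. Also finitely many $G$-conjugates of the $g$ span $Z/[Z,J]Z^q$, so by
Nakayama's lemma they generate $Z/[Z,J^j]Z^q$ as a $J$-module for every $j$. Apply
Lemma 4.2, with $\Gamma=A^*\cap J$, to our Fox matrices with and without the row
for $g$. It shows that each of these conjugates generates a submodule of
$H_1(J^j)$ of dimension $o([J:J^j])$. Hence $e_0=0$. This holds for almost all
$q$, and the three statements follow.
\end{proof}

We call such a $J$ {\bf good} for $A$. If $L^\omega\leq J\leq L$ then $J$ is
good for every window. This has two consequences. First
$H_1(J_A;\q)\cong H_1(J/L^\omega;\q)$. Second, by Corollary 2.6 (i) and transfer,
\begin{equation}
H_2(B;\q)=0\text{ if $B$ is independent in a group between $J/L^\omega$
and $\Pi$}.\tag{4.3}
\end{equation}

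Now let $U\leq A\cap\Pi$ be independent with $tUt^{-1}\leq U$, and put
$U_m=t^{-m}Ut^m$ and $U_\infty=\bigcup U_m$. The mapping torus
$U_\infty\langle t\rangle$ embeds in both $G_A$ and $\overline G$.

\begin{lem}
Let $J$ be good for $A$ and put $U'=U_\infty\cap J_A$. For almost all $q$ the
pro-$q$ completion of $J_A$ has an open subgroup, containing the image of $U'$,
into whose rational abelianisation $H_1(U';\q)$ injects.
\end{lem}
\begin{proof}
We have $H_2(U\cap J;\q)=0$ by Corollary 2.6 (i). So for almost all $q$ the
pro-$q$ completion of $U'$ is free of rank $\beta=\beta_1(U')$, and
$H_2(J_A;\f_q)=0$. The closure of $U'$ in the completion of $J_A$ is a free factor
of an open subgroup, so we need only show that it has rank $\beta$.

Suppose its rank is smaller, and let $V$ be the regular $\f_q$-module of a deep
Frattini quotient of $J_A$. Schreier's formula shows that the kernel of
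$H_1(U';V)\to H_1(J_A;V)$ has dimension at least $\dim V$. This kernel is
$H_2(J_A,U';V)$ and is finite dimensional. By (4.2) for pairs its dimension is at
most that of $H_2(H\cap J,U\cap J;V)$, which is $o(\dim V)$ by independence and
Lemma 4.2. This is a contradiction.
\end{proof}

\section{Extending finite images}

Gerstenhaber and Rothaus \cite{gr} showed that a system of equations over the
unitary group $\mathrm U(n)$ can be solved if its matrix of exponent sums is
non-singular. We need a version in which the presentation is replaced by a
homological hypothesis.

\begin{lem}
Let $\Gamma$ have a finite classifying space and cohomological dimension at most
2. If $U\leq\Gamma$ is free of finite rank and $H_2(\Gamma,U;\q)=0$ then every
homomorphism $U\to\mathrm U(n)$ extends to $\Gamma$.
\end{lem}
\begin{proof}
Extend a basis of $U$ to elements $x_1,\ldots,x_l$ giving a basis of
$H_1(\Gamma;\q)$, and add $y_1,\ldots,y_m$ to get a generating set. The relation
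module is stably free, so after adding trivial generators it is free. Choose
relators $r_i$ giving a basis of it. As $H_2(\Gamma;\q)=0$, there are $m$ of them
and their exponent sums in the $y_j$ form a matrix with determinant $\delta\neq0$.

The kernel of $\langle x,y\,|\,r\rangle\to\Gamma$ is perfect and has finitely
many normal generators $s_j$. Each $s_j$ is a product of commutators of words in
conjugates of these. So in any unitary representation of
$\langle x,y\,|\,r\rangle$ the number $\epsilon=\max\|s_j-1\|$ satisfies
$\epsilon\leq c\epsilon^2$, for a constant $c$. Given $X\in\mathrm U(n)^l$, let
$O_X$ be the open set of $Y\in\mathrm U(n)^m$ with $\|s_j(X,Y)-1\|<1/2c$ for all
$j$, and let $f_X=(r_1,\ldots,r_m):O_X\to\mathrm U(n)^m$. The sets $f_X^{-1}(1)$
together form the compact space of representations of $\Gamma$. So the degree
of $f_X$ over 1 is defined and does not depend on $X$.

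When $X=1$ the map $f_X$ commutes with conjugation by the diagonal torus $T$. The
fixed sets in source and target are open in $T^m$, and their normal bundles are
trivial with the same weights. Apply the localisation formula \cite{ab} to the
pullback of an equivariant Thom form at 1. It shows that the degree is that of the
restriction to $T^m$, which is $\pm\delta^n$ because abelian representations kill
the $s_j$. Thus $f_X^{-1}(1)$ is never empty.
\end{proof}

The next lemma turns long chains of representations into periodic ones.
Arguments of this kind appear in \cite{bs} and \cite{ops}. We use Hrushovski's
theorem \cite{hr}, \cite{var}: if $\alpha,\omega:\mathcal Z\to\mathcal W$ are
dominant morphisms of geometrically irreducible varieties over a finite field, then
$\omega(z)=\Phi(\alpha(z))$ for some geometric point $z$ and some power $\Phi$ of
the Frobenius map.

\begin{lem}
Let $\alpha,\omega:\mathcal Y\to\mathcal X$ be morphisms of affine schemes of finite
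type over $\z$. Call $y_1,\ldots,y_m$ a chain if $\omega(y_i)=\alpha(y_{i+1})$ for
$i<m$. If there are arbitrarily long chains over $\mathbb C$ then there is a chain
over a finite field with $\omega(y_m)=\alpha(y_1)$.
\end{lem}
\begin{proof}
Work over $\overline\q$. We first find an irreducible variety $\mathcal Z$ of chains
whose two ends dominate the same irreducible $\mathcal W\subseteq\mathcal X$. Form a
directed graph on the components of $\mathcal X$, with an arrow for each component of
$\mathcal Y$ that dominates components at both ends. If it has a directed cycle then
a component of the fibre product round the cycle will do. If not then every chain
meets, with bounded gaps, a fixed closed subset $\mathcal X'$ of smaller dimension.
This subset consists of the intersections of components and the closures of the
non-dominant images. Replace $\mathcal X$ by $\mathcal X'$ and $\mathcal Y$ by the
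chains of bounded length with ends in $\mathcal X'$, and use induction.

Now reduce modulo a large prime and apply Hrushovski's theorem. The chains
$z,\Phi(z),\Phi^2(z),\ldots$ fit together, and eventually return to $z$.
\end{proof}

\begin{thm}
Let $U\leq A\cap\Pi$ be free and independent with $tUt^{-1}\leq U$, and let $M_1$
be a finite index normal subgroup of $M=U_\infty\langle t\rangle$. Then
$U_\infty\cap J_A\leq M_1$ for some $J$ which is good for $A$.
\end{thm}
\begin{proof}
Lemma 4.4 with $J=L$ gives a finite index subgroup $\Pi^+$ of $\Pi$ such that
$H_1(U_\infty;\q)$ injects into $H_1(\Pi^+;\q)$. It is normalised by some
$t^k\in M_1$. Let $\rho:M\to GL_n(\z)$ be the regular representation of $M/M_1$.

We claim that $\rho|_U$ extends to any basic subgroup $\Gamma$ of $\Pi^+$ that
contains $U$. Put $\Gamma_m=\langle\Gamma,U_m\rangle$. As $U$ and $U_m$ are
independent of the same rank, $\Gamma_m$ is basic too. Let $\Lambda$ be the
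completion at the augmentation ideal of the rational group algebra of a torsion
free nilpotent quotient of $\Pi$. This quotient has finite rank, so $\Lambda$ is a
Noetherian domain, with field of fractions $E$ say. By approximation we can
arrange that $H_2(\Gamma,U;E)=0$.

The modules $T_m=H_1(\Gamma_m,U_m;\Lambda)$ are successive quotients of one another,
so they stabilise. The Euler characteristic of $(\Gamma_m,U_m)$ is constant, so
$H_2(\Gamma_m,U_m;E)=0$. These pairs have homological dimension at most 2, so the
same holds with coefficients in $\Lambda$. Hence
$H_2(\Gamma_m,U_m;\q)=\Tor_1^\Lambda(\q,T_m)$ stabilises as well. By (4.3) it is the
kernel of $H_1(U_m;\q)\to H_1(\Gamma_m;\q)$, so its direct limit is zero by the choice
of $\Pi^+$. Thus it vanishes for large $m$, and Lemma 5.1 proves the claim.

Let $A^+$ and $H^+$ be the intersections of $\Pi^+$ with $A^*$ and with
$\langle t^iA^*t^{-i}:0\leq i\leq k\rangle$. Let $\mathcal X$ be the scheme of
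$n$-dimensional representations of $A^+$ that agree with $\rho$ on $U$. Let
$\mathcal Y$ be that of representations of $H^+$ whose restrictions to $A^+$ and to
$t^kA^+t^{-k}$ both give points of $\mathcal X$. As $\rho(t^k)=1$, the claim supplies
arbitrarily long chains. By Lemma 5.2 there is a closed chain over a finite field.
This is a finite representation of a cyclic cover of the HNN extension of $H^+$ over
$A^+$, hence of a finite index subgroup of $G_{A^*}$. It kills the stable letter and
agrees with the reduction of $\rho$ on $U$, so also on $U_\infty$. Pull its kernel back
to $G$, take the normal core and intersect with $L$ to obtain $J$.
\end{proof}

\section{Largeness in deficiency 1}

Suppose that admissible pairs exist, and choose $(G,\chi)$ with $\beta_1(K)$ least.
We keep the notation of Section 4.

\begin{lem}
Let $G_1$ have finite index in $L_A\langle t\rangle$, with $H_3(G_1;\q)=0$. Then
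$H_2(\ker\psi;\q)\to H_2(G_1;\q)$ is zero for every $\psi$ from $G_1$ onto $\z$.
\end{lem}
\begin{proof}
The groups $H_i(\ker\psi;\q)$ are finitely generated $\q[s^{\pm1}]$-modules. By the
Wang sequence $s-1$ is surjective on $H_3$ and injective on $H_2$. So $H_3$ is finite
dimensional, and $H_1$ is too by Howie's theorem. The Euler characteristic is zero,
so $H_2$ is finite dimensional, and $s-1$ is surjective on it.
\end{proof}

\begin{lem}
$\Pi$ has no periodic element.
\end{lem}
\begin{proof}
If it has one then, after changing $t$, we have $tu^mt^{-1}=u^n$ with $u\neq1$.

Suppose first that $|m|=|n|$. Here we argue much as in \cite{b1}. Squaring $t$, we may
assume that it commutes with $u$. Take a conjugate $u'$ of $u$ in $\Pi$ that does not
commute with $u$, and a window containing $u$ and the conjugating element. Then $u$
and $u'$ are part of a basis for an open subgroup of a free pro-$q$ completion of $L$.
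Let $J^+$ be its preimage in $L_A$. Some $t^k$ normalises $J^+$ and fixes the classes
of $u$ and $u'$ in $H_1(J^+;\q)$. So $G_1=J^+\langle t^k\rangle$ has $\beta_1\geq3$,
and has a map $\psi$ onto $\z$ that kills $u$ and $t^k$. The torus
$\langle u,t^k\rangle$ is non-zero in $H_2(G_1;\q)$, because the Wang sequence sends it
to the class of $u$. As $H_3(G_1;\q)=0$ by Theorem 4.3, this contradicts Lemma 6.1.

Now let $|m|\neq|n|$. We shall kill a power of $u$ and obtain an admissible pair with
smaller $\beta_1(K)$. Let $Z$ be the commensurator of $\langle u\rangle$ in
$\overline K$. Then $Z\cap\Pi$ is the centraliser of $u$ in $\Pi$, a subgroup of $\q$
on which $t$ acts by $n/m$. As $[K:L]$ is odd, $Z$ acts trivially on it. Let $J_0$ be
the preimage of a deep Frattini subgroup of a free pro-$q$ completion of $L$, with $q$
odd. Choose a window $A$ containing $u$ so that $Z\cap A$ and $Z$ have the same image
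in $K/J_0$. Let $h$ generate $Z\cap H\cap J_0$. Then $Z\cap A\cap J_0$ is generated by
some $h^d$, and $th^dt^{-1}=h^{d'}$ with $|d|\neq|d'|$.

Let $J\leq J_0$ be good for $A$ with $h\in J_A$. By (4.1) we can choose
representatives $g_1,\ldots,g_l\in A$ for the cosets in $K/J$ of the image of
$Z\cap H$, which is also the image of $Z\cap A$. Put $h_i=g_ihg_i^{-1}$. We claim that
the $h_i$ are linearly independent in $H_1(J_A;\q)$.

Let $R_A\leq\z^l$ be the lattice of relations between the $h_i^d$ in
$H_1(A\cap J;\z)$, and $R_H$ that between the $h_i$ in $H_1(H\cap J;\z)$. Clearly
$dR_A\leq R_H$. By Theorem 4.3 the first map in (4.2), for $i=1$ and over $\q$, is given
by a non-singular square matrix. It takes the span of the $h_i^d$ into that of the
$h_i$, so $R_A$ and $R_H$ have the same rank. By Lemma 2.7 the group
$B=\langle A\cap J,h_1,\ldots,h_l\rangle$ is an amalgam, so $dR_A$ is the lattice of
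relations between the $h_i$ in $H_1(B;\z)$. Thus $R_H/dR_A$ is a torsion subgroup of
$H_1(B;\z)$ which dies in $H_1(H\cap J;\z)$. As $B$ is independent in $H\cap J$,
Corollary 2.6 (i) gives $R_H=dR_A$.

The same argument with $tAt^{-1}$ shows that $R_H$ is $d'R_A$ with its coordinates
permuted. Comparing shortest vectors gives $R_A=R_H=0$. So our non-singular matrix is
block triangular, with a block of size $l$ whose cokernel has the $h_i$ as a
$\q$-basis. This cokernel injects into $H_1(J_A;\q)$, which proves the claim.

Let $G^\flat$ be the quotient of $G_A$ by the normal closure $P$ of $h$, and write
$\flat$ for images in it. The $h_i$ span $(P/[P,J_A])\otimes\q$, so the claim and the
five term exact sequence give $H_2(J^\flat;\q)=0$. By transfer the same holds for every
member of $\lat(G^\flat)$ that contains $\Sigma^\flat$, where $\Sigma^\flat$ is the image
of a finite normal generating set for the kernel of $G_A\to G_{A^*}$. We saw that
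$L^\omega$ dies in $H_1(J_A;\q)$ whenever $L^\omega\leq J\leq L$. So by induction along
a chain, every subgroup below $J_0^\flat$ contains the image of $L^\omega$, and hence
contains $\Sigma^\flat$.

Finally take $J=J_0$. Then $\beta_1(J_0^\flat)\geq1+[L:J_0]-l$, and $l$ is at most
$[K:J_0]$ divided by the order of $u$ modulo $J_0$. So $\beta_1(J_0^\flat)\geq2$ if $J_0$
is deep enough, and $G^\flat$ is admissible. The finite group $K/J_0$ permutes the
independent classes $h_i$, so $h$ is non-zero in $H_1(K_A;\q)$. Hence
$\beta_1(K^\flat)<\beta_1(K)$, contrary to our choice.
\end{proof}

For the remaining case we use a theorem of Huang and Wise \cite{huw}. Take a finite graph
of hyperbolic virtually compact special groups, with edge groups quasiconvex in the vertex
groups. It has finite stature if each vertex group contains only finitely many conjugacy
classes of infinite subgroups that are pointwise stabilisers of subtrees containing that
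vertex. They prove that in this case the quasiconvex subgroups of the vertex groups are
separable in the fundamental group.

\begin{thm}
Let $G$ be finitely presented and let $K$ be the kernel of a map from $G$ onto $\z$.
Suppose that every finite index subgroup $J$ of $K$ which is normal in $G$ has
$H_2(J;\q)=0$, and that one of them has $\beta_1(J)\geq2$. Then $G$ is large.
\end{thm}
\begin{proof}
If not then $J\langle t\rangle$ is admissible, with $L_0=J$ and $\Sigma$ empty. So we may
work with a minimal admissible pair as above, and we seek a contradiction.

{\it Suppose that $\Pi$ has no persistent family.} Take any window, and let
$L_A\langle t\rangle$ act on its Bass-Serre tree. Paths that change direction have cyclic
stabilisers by Corollary 2.6 (ii). As $A\cap\Pi$ is not persistent, there is $n$ such that
all paths of length $n$ have cyclic stabilisers. In particular $A\cap\Pi\neq H\cap\Pi$. By
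quasiconvexity there are only finitely many orbits of paths of each length with infinite
stabiliser.

Let $\gamma$ be a longer path with infinite stabiliser, and let $Z_0,Z_1,\ldots$ be the
stabilisers of its successive subpaths of length $n$. Their images in $\Pi$ lie in one
centraliser, so are of the form $q_i\z\leq\q$ with $q_i>0$. The ratios $q_{i+1}/q_i$ come
from a fixed finite set. If an element $w$ carries the $i$th subpath to the $j$th then
$\chi(w)=0$ by Lemma 6.2. So the image of $w$ lies in $\Pi$ and centralises that of $Z_i$,
giving $q_i=q_j$. Hence all $q_i/q_0$ come from a fixed finite set, and the stabiliser of
$\gamma$ has bounded index in $Z_0$.

Thus the stabilisers of paths from a vertex form finitely many conjugacy classes in the
vertex group. They are quasiconvex, so by finite height \cite{gmrs} the same is true of their
infinite intersections. We have finite stature, so $A\cap\Pi$ is separable. Its image in some
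finite quotient is then smaller than that of $H\cap\Pi$, contrary to (4.1).

Therefore Theorem 3.2 applies. We change $t$ to the element $w$ given there, and choose a
window containing $U$.

{\it Suppose that $U$ is a closed surface group.} By (4.3) it is non-orientable. Lemma 4.4
gives a finite index subgroup $\Pi^+\geq U$ of $\Pi$, normalised by some $t^k$, in which
$H_1(U;\q)$ injects. By Corollary 2.6 (i) the torsion injects too, so
$H_1(U;\z)\leq H_1(\Pi^+;\z)$. The quotient of $H_1(\Pi^+;\z)$ by the kernel of the
orientation character of $U$ is a finitely generated $\z[t^{\pm k}]$-module, hence is
residually finite. So there is $J\in\lat$ between $L^\omega$ and $L$ such that $U\cap J$ is
orientable, contrary to (4.3).

{\it Suppose that $U$ is free.} By Lemma 6.2 the mapping torus $M=U_\infty\langle t\rangle$
has no Baumslag-Solitar subgroup, so it is hyperbolic \cite{mu}. The endomorphism is
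irreducible and of infinite order, so it has an expanding train track representative with
irreducible transition matrix \cite{dv}. Then $M$ is cubulated by Hagen and Wise \cite{hw2} and
virtually compact special by Agol \cite{ag}; see also \cite{oa}. So a finite index normal
subgroup $M_1$ of $M$ maps onto $F_2$.

Take $J$ from Theorem 5.3, put $U'=U_\infty\cap J_A$, and let $J^+\leq J_A$ be the preimage of
the open subgroup in Lemma 4.4. Choose $t^k\in M_1$ normalising $J^+$, and set
\[M^+=U'\langle t^k\rangle,\qquad G^+=J^+\langle t^k\rangle.\]
We have $H_2(J^+;\f_q)=H_3(J^+;\f_q)=0$, so $H_3(G^+;\q)=0$. As $H_1(U';\q)$ injects into
$H_1(J^+;\q)$, the Wang sequences show that $H_2(M^+;\q)$ injects into $H_2(G^+;\q)$ and that
$\beta_1(G^+)\geq\beta_1(M^+)$.

Now $M^+$ has finite index in $M_1$, so it has a map $\phi$ onto $\z$ that factors through a
surjection onto $F_2$. It has a finite aspherical 2-complex of Euler characteristic zero, so
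$H_2(\ker\phi;\q)$ is a non-zero free $\q[s^{\pm1}]$-module. Its image in $H_2(M^+;\q)$ is
therefore non-zero. The restriction map $H^1(G^+;\q)\to H^1(M^+;\q)$ either has a non-zero
kernel or is an isomorphism. In both cases some map from $G^+$ onto $\z$ kills $\ker\phi$,
which contradicts Lemma 6.1.
\end{proof}

\begin{thm}
If $G$ has a presentation of deficiency 1 then either $G$ is large or every finite image of
$G$ is metacyclic.
\end{thm}
\begin{proof}
Suppose that $G$ is not large, and let $K$ be the kernel of a map $\chi$ onto $\z$. Let $J$ be
the intersection of $K$ with a finite index subgroup of $G$, and let $X_J$ be the corresponding
cover of the presentation complex. It is an infinite cyclic cover of a finite 2-complex with
Euler characteristic zero. So for any prime field $k$, the $k[t^{\pm1}]$-module $H_2(X_J;k)$ is
free of the same rank as $H_1(X_J;k)$, and it vanishes by Howie's theorem. Hence $H_2(J;\q)=0$
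and $H_1(J;\z)$ is torsion free. By Theorem 6.3 the rank of $H_1(J;\z)$ is at most 1.

Let $Q$ be the image of $K$ in a finite quotient of $G$. It is enough to show that $Q$ is
cyclic. Every subgroup of $Q$ has cyclic abelianisation. So the Sylow subgroups of $Q$ are
cyclic, which implies that $Q'$ and $Q/Q'$ are cyclic. If $\beta_1(K)=0$ then $K$ is perfect and
$Q$ is trivial. Otherwise let $J$ be the preimage of $Q'$ in $K$. Then $H_1(J;\z)\to H_1(K;\z)$
is a non-zero map between torsion free groups of rank 1, so it is injective and $K$ acts
trivially on $H_1(J;\z)$. Thus $Q'$ is central, so $Q$ is abelian and hence cyclic.
\end{proof}

In the second case the finite residual of $G$ is $G''$, because finitely generated metabelian
groups are residually finite. We can now answer Questions 18 and 19 of \cite{b2}.

\begin{co}
A residually finite group with a presentation of positive deficiency is large, or is isomorphic
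to $\z$ or to some $BS(1,n)$.
\end{co}
\begin{proof}
By \cite{bp} and Theorem 6.4 it is large or metabelian. Wilson \cite{wil} showed that the soluble
groups of deficiency 1 are $\z$ and the $BS(1,n)$.
\end{proof}

\begin{co}
For a group $G$ with a presentation of positive deficiency, and in particular for a non-cyclic
finitely generated 1-relator group, the following are equivalent:\\
(i) $G$ is large;\\
(ii) $G$ has infinite virtual first Betti number;\\
(iii) the abelianisation of some finite index subgroup needs at least three generators;\\
(iv) some finite image of $G$ is not metacyclic.
\end{co}
\begin{proof}
Each condition implies the next, because subgroups and quotients of metacyclic groups are
metacyclic. That (iv) implies (i) follows from \cite{bp} and Theorem 6.4.
\end{proof}

\section{Problem List}

{\bf 1.} (See \cite{b2} Question 23.) Is largeness decidable for 2-generator 1-relator
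presentations?\\
{\bf Notes:} By Corollary 6.6 this is the problem of deciding whether all finite images are
metacyclic. We have no procedure which confirms that they are.\\[6pt]
{\bf 2.} (See \cite{b2} Question 15.) Is a group of deficiency 0 large if its first Betti number
is big enough?\\
{\bf Notes:} In deficiency 1 a first Betti number of 3 is enough, by Corollary 6.6. Our proof needs
the Euler characteristic to be zero in order to make second homology vanish, so it says nothing
here.

\begin{thebibliography}{99}

\bibitem{aw} B.\,Abdenbi and D.\,T.\,Wise, Negative immersions and finite height mappings.
{\it Israel J. Math.} (2026).

\bibitem{ag} I.\,Agol, The virtual Haken conjecture. {\it Doc. Math.} {\bf 18} (2013), 1045--1087.

\bibitem{aj} Y.\,Antol\'{\i}n and A.\,Jaikin-Zapirain, The Hanna Neumann conjecture for surface
groups. {\it Compos. Math.} {\bf 158} (2022).

\bibitem{ab} M.\,F.\,Atiyah and R.\,Bott, The moment map and equivariant cohomology.
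{\it Topology} {\bf 23} (1984), 1--28.

\bibitem{bp} B.\,Baumslag and S.\,J.\,Pride, Groups with two more generators than relators.
{\it J. London Math. Soc.} {\bf 17} (1978), 425--426.

\bibitem{blls} N.\,Bergeron, P.\,Linnell, W.\,L\"uck and R.\,Sauer, On the growth of Betti numbers in
$p$-adic analytic towers. {\it Groups Geom. Dyn.} {\bf 8} (2014).

\bibitem{bf} M.\,Bestvina and M.\,Feighn, Stable actions of groups on real trees.
{\it Invent. Math.} {\bf 121} (1995), 287--321.

\bibitem{bs} A.\,Borisov and M.\,Sapir, Polynomial maps over finite fields and residual finiteness of
mapping tori of group endomorphisms. {\it Invent. Math.} {\bf 160} (2005), 341--356.

\bibitem{bow} B.\,H.\,Bowditch, Cut points and canonical splittings of hyperbolic groups.
{\it Acta Math.} {\bf 180} (1998), 145--186.

\bibitem{b1} J.\,O.\,Button, Large groups of deficiency 1. {\it Israel J. Math.} {\bf 167} (2008).

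\bibitem{b2} J.\,O.\,Button, Largeness of LERF and 1-relator groups. arXiv:0803.3805.

\bibitem{cohn} P.\,M.\,Cohn, {\it Free ideal rings and localization in general rings}.
Cambridge Univ. Press, 2006.

\bibitem{dv} W.\,Dicks and E.\,Ventura, {\it The group fixed by a family of injective endomorphisms of
a free group}. Contemp. Math. 195, Amer. Math. Soc., 1996.

\bibitem{dun} M.\,J.\,Dunwoody, Accessibility and groups of cohomological dimension one.
{\it Proc. London Math. Soc.} {\bf 38} (1979), 193--215.

\bibitem{fh} M.\,Feighn and M.\,Handel, Mapping tori of free group automorphisms are coherent.
{\it Ann. of Math.} {\bf 149} (1999), 1061--1077.

\bibitem{fi} S.\,P.\,Fisher, On the cohomological dimension of kernels of maps to $\z$. Preprint (2024).

\bibitem{gr} M.\,Gerstenhaber and O.\,S.\,Rothaus, The solution of sets of equations in groups.
{\it Proc. Nat. Acad. Sci. U.S.A.} {\bf 48} (1962), 1531--1533.

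\bibitem{gmrs} R.\,Gitik, M.\,Mitra, E.\,Rips and M.\,Sageev, Widths of subgroups.
{\it Trans. Amer. Math. Soc.} {\bf 350} (1998), 321--329.

\bibitem{hw1} M.\,F.\,Hagen and D.\,T.\,Wise, Cubulating hyperbolic free-by-cyclic groups: the general
case. {\it Geom. Funct. Anal.} {\bf 25} (2015).

\bibitem{hw2} M.\,F.\,Hagen and D.\,T.\,Wise, Cubulating hyperbolic free-by-cyclic groups: the
irreducible case. {\it Duke Math. J.} {\bf 165} (2016).

\bibitem{how} J.\,Howie, Free subgroups in groups of small deficiency.
{\it J. Group Theory} {\bf 1} (1998), 95--112.

\bibitem{hr} E.\,Hrushovski, The elementary theory of the Frobenius automorphisms. arXiv:math/0406514.

\bibitem{huw} J.\,Huang and D.\,T.\,Wise, Stature and separability in graphs of groups. Preprint (2019).

\bibitem{j1} A.\,Jaikin-Zapirain, The base change in the Atiyah and the L\"uck approximation
conjectures. {\it Geom. Funct. Anal.} {\bf 29} (2019).

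\bibitem{j2} A.\,Jaikin-Zapirain, Free $\q$-groups are residually torsion-free nilpotent.
{\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 57} (2024).

\bibitem{j3} A.\,Jaikin-Zapirain, Free groups are $L^2$-subgroup rigid. Preprint (2024).

\bibitem{jl} A.\,Jaikin-Zapirain and D.\,L\'opez-\'Alvarez, The strong Atiyah and L\"uck approximation
conjectures for one-relator groups. {\it Math. Ann.} {\bf 376} (2020).

\bibitem{jon} S.\,J\o ndrup, On finitely generated flat modules. {\it Math. Scand.} {\bf 26} (1970).

\bibitem{km} O.\,Kharlampovich and A.\,Miasnikov, Relative hyperbolicity of one-relator groups and their
Baumslag-Solitar subgroups. arXiv:2612.24512.

\bibitem{ki} D.\,Kielak, Residually finite rationally solvable groups and virtual fibring.
{\it J. Amer. Math. Soc.} {\bf 33} (2020), 451--486.

\bibitem{li} M.\,Linton, The geometry of subgroups of mapping tori of free groups. Preprint (2025).

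\bibitem{lo} M.\,Lothaire, {\it Combinatorics on words}. Addison-Wesley, 1983.

\bibitem{lu} A.\,Lubotzky, Combinatorial group theory for pro-$p$ groups.
{\it J. Pure Appl. Algebra} {\bf 25} (1982), 311--325.

\bibitem{mu} J.\,P.\,Mutanguha, The dynamics and geometry of free group endomorphisms.
{\it Adv. Math.} {\bf 384} (2021).

\bibitem{oa} OpenAI, Virtual compact specialness of hyperbolic one-relator groups. Preprint (2026),
\texttt{github.com/openai/math}.

\bibitem{ops} A.\,Ovchinnikov, G.\,Pogudin and T.\,Scanlon, Effective difference elimination and
Nullstellensatz. {\it J. Eur. Math. Soc.} {\bf 22} (2020).

\bibitem{st} J.\,Stallings, Homology and central series of groups. {\it J. Algebra} {\bf 2} (1965),
170--181.

\bibitem{var} Y.\,Varshavsky, Intersection of a correspondence with a graph of Frobenius.
{\it J. Algebraic Geom.} {\bf 27} (2018).

\bibitem{wil} J.\,S.\,Wilson, Soluble groups of deficiency 1. {\it Bull. London Math. Soc.} {\bf 28}
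(1996), 476--480.

\bibitem{wise} D.\,T.\,Wise, {\it The structure of groups with a quasiconvex hierarchy}.
Ann. of Math. Studies 209, Princeton Univ. Press, 2021.

\bibitem{cg} Coherence and graphs of groups. arXiv:2612.48222.

\bibitem{pf1} The Strong Parafree Conjecture and the Baumslag-Mikhailov Problem. arXiv:2612.22867.

\bibitem{pf2} Pronilpotent completions of groups and concordance theory. arXiv:2612.34007.

\end{thebibliography}
\end{document}
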